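\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\title{Every smooth super-Ricci flow is a collapsed limit of Ricci flows}
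\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every smooth super-Ricci flow on a closed weighted manifold is a limit of Ricci flows on closed manifolds of higher dimension. The convergence holds in the measured Gromov--Hausdorff sense, uniformly in time, and includes the heat flows. Hence, among smooth flows, the super-Ricci flows are exactly the limits of Ricci flows. The approximating flows collapse along circle bundles over Calabi--Yau manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}
On a manifold evolving by Ricci flow, the heat flow does not increase Lipschitz constants and its dual does not increase Kantorovich distances. McCann and Topping \cite{mt} showed that these properties characterize the supersolutions $\partial_tg+2\Ric\geq0$. Sturm \cite{sturm} extended such \emph{super-Ricci flows} to time-dependent metric measure spaces by means of the convexity of the Boltzmann entropy. On these spaces the heat flow and its adjoint were constructed in \cite{ks}, and Kopfer \cite{kopfer} realized them as gradient flows of Cheeger's energy and of the entropy. Bamler's compactness theory \cite{bam1} is a theory of super-Ricci flows as well.

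One purpose of these theories is to describe limits of Ricci flows. The equation is relaxed to an inequality because the inequality passes to the limit, and it is natural to ask how much is given away. For non-collapsed limits the equation survives on the regular part \cite{bam2}. Under collapse with bounded curvature it is replaced by a coupled parabolic system \cite{lott}. One might therefore expect the limits of Ricci flows to form a thin subclass of the super-Ricci flows, singled out by further conditions.

We show that, in the absence of a dimension bound, there are no further conditions on smooth flows.

We fix $T>0$. All manifolds are closed and connected. A \emph{weighted flow} $(M,g,f)$ consists of metrics $g_t$ and functions $f_t$ which are smooth on $M\times[0,T]$. It is a \emph{super-Ricci flow} if
\begin{equation}\label{theta}
\Theta:=\tfrac12\partial_tg+\Ric+\nabla^2f\geq0,
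\end{equation}
and a \emph{Ricci flow} if $f=0$ and $\Theta=0$. We write $d_t$ for the distance of $g_t$, $W_t$ for the associated $L^2$-Kantorovich distance, and $m_t$ for the probability measure proportional to $e^{-f_t}\vol_{g_t}$. The heat flow $P_{t,s}$, $s\leq t$, is the solution operator of $\partial_t\varphi=\Delta\varphi-\langle\nabla f,\nabla\varphi\rangle$.

\subsubsection*{Limits of Ricci flows}
We say that weighted flows $(M^j,g^j,f^j)$ \emph{converge} to $(M,g,f)$ if there are continuous surjections $\pi^j\colon M^j\to M$, independent of time, such that as $j\to\infty$
\begin{description}
\item[C1] $\sup_t\sup_{z,z'}|d^j_t(z,z')-d_t(\pi^jz,\pi^jz')|\to0$,
\item[C2] $\sup_tW_t(\pi^j_\#m^j_t,m_t)\to0$,
\item[C3] $\sup_{s\leq t}\|P^j_{t,s}(\varphi\circ\pi^j)-(P_{t,s}\varphi)\circ\pi^j\|_\infty\to0$ for every $\varphi\in C(M)$.
\end{description}
The first two conditions give measured Gromov--Hausdorff convergence, uniformly in time. The third gives convergence of the heat flows and, by duality, of the adjoint heat flows, that is, of the two gradient flows studied in \cite{kopfer}. Our main result is the following (cf. Section \ref{secmain}).

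\begin{thma}
A weighted flow $(M,g,f)$ is a limit of Ricci flows on closed manifolds if and only if it is a super-Ricci flow. In this case the Ricci flows can be chosen on manifolds $M\times F^j$, where $F^j$ is a product of circle bundles over Calabi--Yau manifolds and $\pi^j$ is the projection.
\end{thma}

The `only if' part is standard. By the `if' part, each of the following is a limit of Ricci flows:
\begin{itemize}
\item every static weighted manifold with $\Ric+\nabla^2f\geq0$;
\item every \emph{backward} Ricci flow with $\Ric\geq0$, for instance an expanding round sphere;
\item every weighted flow whatsoever, after replacing $g_t$ by $e^{Kt}g_t$ with $K$ large.
\end{itemize}
Moreover, a class of flows which contains the Ricci flows of all dimensions and is closed under convergence must contain all smooth super-Ricci flows. In this sense the definition in \cite{sturm} cannot be strengthened without losing stability.

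\subsubsection*{Collapse along Calabi--Yau fibres}
A product $F$ of circle bundles over Calabi--Yau manifolds carries natural metrics $q^\delta(u)$ of diameter $O(\delta)$. They are parametrized by a finite-dimensional Riemannian manifold $(\M,\kappa)$ of K\"ahler classes and circle radii. On $\M$ there are two explicit functions, the logarithmic volume $\ell$ and the energy $E$ of the curvature of the bundle, see Section \ref{seccell}. For metrics $g_t$ on $M$ and maps $u_t\colon M\to\M$ with tension field $\tau(u)$ we consider the \emph{reduced system}
\begin{equation}\label{red}
\begin{aligned}
\partial_tg&=-2\Ric+2\nabla^2(\ell\circ u)+2u^*\kappa,\\
\partial_tu&=\tau(u)+du\big(\nabla(\ell\circ u)\big)-\grad E(u).
\end{aligned}
\end{equation}
Each solution defines a super-Ricci flow with $f=-\ell\circ u$ and $\Theta=u^*\kappa$. Theorem A is a consequence of the next two results, cf. Theorems \ref{collapse} and \ref{dense}.

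\begin{thmb}
For every smooth solution $(g,u)$ of \eqref{red} on $M\times[0,T]$ there are Ricci flows on $M\times F$ which converge to $(M,g,-\ell\circ u)$.
\end{thmb}

\begin{thmc}
Every super-Ricci flow can be approximated by solutions of \eqref{red} with varying $F$. The approximation is uniform in time and smooth in space, and the weights are compared up to functions of time.
\end{thmc}

The obstacle in Theorem C is that the tensor $\Theta=u^*\kappa$ is produced by a parabolic equation, which tends to dissipate it. For flat torus fibres with a flat connection, for instance, the maximum principle gives $\tr\Theta\leq\dim M/(2t)$. In order to prescribe $\Theta$ at a later time we need fibres which remain small throughout, but whose geometry becomes strongly unstable at that time. We obtain them from the failure of convexity of $E$ on the K\"ahler cone. For suitable Calabi--Yau manifolds, $E$ has gradient flow lines $\bar u$ whose squared speed is concentrated near any given time. If $\bar u$ is run with a small delay proportional to a function $\varphi$ on $M\times[0,T]$, then to first order $\varphi$ solves the heat equation, and many copies of the fibre together contribute $\kappa(\bar u',\bar u')\,d\varphi\otimes d\varphi$ to $\Theta$. Sums of such terms approximate any given $\Theta$.

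\subsubsection*{Related work}
Synthetic conditions which single out the Ricci flows among the super-Ricci flows have been proposed in \cite{sturm,els,fhs,lak}. Quotients of super-Ricci flows by compact groups are super-Ricci flows by \cite{gkms}. The closest predecessor of \eqref{red} is Lott's reduction of the Ricci flow on torus bundles \cite{lott}, see also \cite{gs}. Without the potential $E$, and up to diffeomorphisms, \eqref{red} is the flow of List \cite{list} and M\"uller \cite{mueller}. Collapse along Calabi--Yau fibres is well studied for the K\"ahler--Ricci flow, where a Weil--Petersson term plays the role of $u^*\kappa$ \cite{st,twy}. These works identify the limits in particular collapsing situations. We are not aware of an earlier result which realizes arbitrary super-Ricci flows as limits.

Several ingredients come from elsewhere. The metric on the K\"ahler cone is studied in \cite{wilson,mag}, and potentials of the type of $E$ are familiar from flux compactifications \cite{dk}. The proof of Theorem B follows the usual scheme for adiabatic limits, in which a formal solution of high order is corrected by a linear estimate, cf. \cite{fine}. The question is analogous to the reverse Burnett conjecture in general relativity \cite{hl}, and Nash's embedding theorem is used for a similar purpose in \cite{tao}.

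\subsubsection*{Organization of the article}
In Section \ref{seccell} we collect facts on Calabi--Yau metrics and define the data in \eqref{red}. In Section \ref{seccollapse} we prove Theorem B. In Section \ref{secprofile} we construct the gradient flow lines with concentrated speed, and in Section \ref{secdense} we use them to prove Theorem C. Section \ref{secmain} contains the proof of Theorem A.

\section{Circle bundles over Calabi--Yau manifolds}\label{seccell}
By a \emph{Calabi--Yau manifold} we mean a closed K\"ahler manifold $(X,J)$ with trivial canonical bundle and $b_1(X)=0$. This class is closed under products. By Yau's theorem \cite{yau} each class $\omega$ in the K\"ahler cone $\mathcal C(X)\subset H^{1,1}(X,\R)$ determines a unique Ricci-flat K\"ahler metric $\gamma(\omega)$. It depends smoothly on $\omega$, and its volume form is a constant multiple of a probability measure $\sigma$ which does not depend on $\omega$.

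Norms of tensors are full contractions, and $\Delta_L=\Delta+\Rm*$ denotes the Lichnerowicz Laplacian on symmetric $2$-tensors. We use the following known facts, see \cite[Chapter 12]{besse}, \cite[Theorem 1.1]{dww} and \cite[Corollary 4]{akww}.

\begin{Prop}\label{known}
The following holds for the metric $\gamma(\omega)$.
\begin{enumerate}
\item $\Delta_L\leq0$, and $\dim\ker\Delta_L$ does not depend on $\omega$.
\item Each $k\in\ker\Delta_L$ is divergence-free, has constant trace, and is the initial velocity of a smooth curve of Ricci-flat metrics starting in $\gamma(\omega)$.
\item $\ker\Delta_L$ is the sum of its $J$-invariant and its $J$-anti-invariant part. The former consists of the tensors $d\gamma(\alpha)$, $\alpha\in H^{1,1}(X,\R)$, and $d\gamma(\alpha)$ corresponds via $J$ to the harmonic representative of $\alpha$.
\end{enumerate}
\end{Prop}

Put $\Phi(\omega)=-\log\int_X\omega^{\dim_{\mathbb C}X}$. By the Hodge--Riemann relations the Hessian of $\Phi$ is positive definite on the K\"ahler cone of any closed K\"ahler manifold. In our case, with $\alpha$ harmonic,
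\begin{equation}\label{hodge}
\Phi''(\alpha,\alpha)=\frac12\int|\alpha|^2d\sigma=\frac12\int|d\gamma(\alpha)|^2d\sigma .
\end{equation}

\begin{Def}
A \emph{cell} is a Calabi--Yau manifold $X$ together with an integral class $c$ of type $(1,1)$. On $\M=\mathcal C(X)\times\R$, whose points we denote by $u=(\omega,\lambda)$, we set
\[
\kappa=\tfrac12\Phi''+d\lambda^2,\qquad E=\tfrac14e^{2\lambda}\Phi''(c,c),\qquad\ell=\lambda-\Phi .
\]
\end{Def}

Let $F\to X$ be the principal $\R/\mathbb Z$-bundle with Euler class $c$. We choose connection forms $\theta(\omega)$, depending smoothly on $\omega$, whose curvature $\Omega=d\theta(\omega)$ is the $\gamma(\omega)$-harmonic representative of $c$. On $F$ we define the metrics
\[
q^\delta(u)=\delta^2\gamma(\omega)+\delta^4e^{2\lambda}\theta(\omega)^2 .
\]
Their volume form is $e^{\ell(u)}$ times a form independent of $u$. By \eqref{hodge} we have $E=\frac18e^{2\lambda}\int|\Omega|^2d\sigma$. The variation of $\Omega$ is exact and hence orthogonal to $\Omega$. Writing $(\Omega\circ\Omega)_{ab}=\Omega_{ac}\Omega_b{}^c$ we thus obtain
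\begin{equation}\label{dE}
dE(\alpha,\dot\lambda)=\frac14e^{2\lambda}\int\Big(\dot\lambda|\Omega|^2-\langle\Omega\circ\Omega,d\gamma(\alpha)\rangle\Big)d\sigma .
\end{equation}
The gradient flow $u'=-\grad E(u)$ on $(\M,\kappa)$ reads
\begin{equation}\label{ode}
\Phi''(\omega',\cdot)=-\tfrac12e^{2\lambda}\Phi'''(c,c,\cdot),\qquad\lambda'=-\tfrac12e^{2\lambda}\Phi''(c,c).
\end{equation}

\begin{Def}
An \emph{energy profile} is a function $e(t)=E(\bar u(t))$, where $\bar u\colon[0,T]\to\M$ solves \eqref{ode} for some cell.
\end{Def}

\begin{lma}\label{profile}
We have $\kappa(\bar u',\bar u')=-e'$ and $d\ell(\bar u')=2e$.
\end{lma}
\begin{proof}
The first identity holds for every gradient flow. By homogeneity $\Phi''(\omega,\cdot)=-\Phi'$ and $\Phi'''(\omega,\cdot,\cdot)=-2\Phi''$. Hence \eqref{ode} gives $\Phi'(\omega')=-4e$ and $\lambda'=-2e$.
\end{proof}

A \emph{configuration} is a finite list of cells $(X_i,c_i)_{i=1}^r$, with repetitions allowed. For a configuration we let $X$, $F$, $\M$ and $\sigma$ be the products, and $\gamma$, $q^\delta$, $\kappa$, $E$ and $\ell$ the sums, of the data of its cells. These are the objects in \eqref{red}. Note that $H^{1,1}(X,\R)=\bigoplus_iH^{1,1}(X_i,\R)$.

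\section{Collapsing Ricci flows}\label{seccollapse}
In this section we fix a configuration and a smooth solution $(g,u)$ of \eqref{red} on $M\times[0,T]$. We abbreviate $\ell\circ u$ by $\ell$. On $Z=M\times F$, with projection $\pi\colon Z\to M$, we consider the metrics
\[
\bar G_t=g_t+q^\delta(u_t(x)),\qquad x\in M.
\]
The \emph{Ricci--DeTurck flow} with background $\bar G$ is
\begin{equation}\label{rdt}
\partial_tG=-2\Ric(G)+\mathcal L_{V}G,\qquad V^C=V(G,\bar G)^C=G^{AB}\big(\Gamma(G)-\Gamma(\bar G)\big)^C_{AB}.
\end{equation}
Constants $C$ do not depend on $\delta$, and $\bar\nabla$ is the connection of $\bar G$.

\begin{thm}\label{collapse}
For all small $\delta>0$ there is a solution $G$ of \eqref{rdt} on $Z\times[0,T]$ with
\begin{equation}\label{close}
|G-\bar G|_{\bar G}+\delta|\bar\nabla G|_{\bar G}\leq C\delta^2 .
\end{equation}
The associated Ricci flows on $Z$ converge to $(M,g,-\ell)$ as $\delta\to0$, with respect to the map $\pi$.
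\end{thm}

\subsection{The rescaled equation}
All tensors on $Z$ will be invariant under the torus $(\R/\mathbb Z)^r$. Fix a connection $\theta^0$ on $F\to X$ and put $a_i=\theta_i(\omega_i)-\theta_i^0$. Let $\mathcal H=TM\oplus\R^r$. For $\delta\neq0$ the map
\[
I_\delta(\xi,v,\zeta)=\delta^{-1}\xi^{\rm hor}+v+\delta^{-2}\zeta,\qquad\xi\in TX,\ v\in TM,\ \zeta\in\R^r,
\]
identifies sections of $TX\oplus\mathcal H$ over $M\times X$ with invariant vector fields on $Z$. We describe an invariant tensor $G$ by $U=I_\delta^*G$. In particular $\bar G$ corresponds to
\[
\bar U_\delta=\gamma(\omega)+g+\sum_ie^{2\lambda_i}(d\zeta_i+\delta a_i)^2 .
\]

Choose coordinates $y^a$ on $X$ and $x^\mu$ on $M$. Let $(e_A)=(e_a,e_\mu,e_i)$ be the images under $I_\delta$ of the coordinate fields and of the standard basis of $\R^r$. On invariant functions $\delta e_a$, $\delta e_\mu$, $\delta e_i$ act as $\partial_a$, $\delta\partial_\mu$, $0$. The only non-zero brackets are $[e_a,e_b]=-\sum_id\theta^0_i(\partial_a,\partial_b)e_i$. By Koszul's formula the connection coefficients multiplied by $\delta$, and the curvature components multiplied by $\delta^2$, extend smoothly to $\delta=0$. So \eqref{rdt} takes the form
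\begin{equation}\label{resc}
\delta^2\partial_tU=\N_\delta(U).
\end{equation}
Here $\N_\delta(U)$ is a smooth function of $(\delta,x,y,t)$ and of the derivatives of $U$ up to second order with respect to $\partial_a$ and $\delta\partial_\mu$. Its principal part is $U^{AB}(\delta e_A)(\delta e_B)U$. We record three properties of this operator.

\emph{Parity.} Let $\iota$ be the identity on $TX$ and minus the identity on $\mathcal H$. We call $h$ \emph{even} if $\iota^*h=h$ and \emph{odd} if $\iota^*h=-h$. The odd tensors are those with only mixed $TX\times\mathcal H$ components. Since $I_{-\delta}=-I_\delta\iota$ and $\bar G$ depends only on $\delta^2$, we have
\begin{equation}\label{parity}
\bar U_{-\delta}=\iota^*\bar U_\delta,\qquad\N_{-\delta}(\iota^*U)=\iota^*\N_\delta(U).
\end{equation}

\emph{The limit $\delta=0$.} The operator $\N_0$ acts on each $\{x\}\times X$ separately. It is the Ricci--DeTurck operator for translation-invariant metrics on $X\times\mathcal H_x$, and the background is the Ricci-flat product $\bar U_0$. Its linearization $L$ at $\bar U_0$ is the Lichnerowicz Laplacian of this product. On the three blocks of a tensor it acts as $\Delta_L$ of $\gamma$, as the Hodge Laplacian on $1$-forms, and as the Laplacian on functions. By Proposition \ref{known} and $b_1(X)=0$ we have $L\leq0$ and
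\[
\K:=\ker L=\ker\Delta_L^\gamma\oplus\mathrm{Sym}^2\mathcal H_x^* .
\]
Thus $\K$ consists of even tensors and has constant dimension. It is a smooth vector bundle over $M\times[0,T]$. The $L^2(\sigma)$-projection $\Pi$ onto $\K$ and the inverse $L^{-1}$ on $\K^\perp$ depend smoothly on $(x,t)$.

\emph{The linearization.} The linearization of $\N_\delta$ at $\bar U_\delta$ is $\delta^2$ times the Lichnerowicz Laplacian $\bar\Delta_L$ of $\bar G$. We expand it as
\[
\delta^2\bar\Delta_L=L+\delta L_1+\delta^2L_2+\dots
\]
Derivatives along $M$ enter $\bar\Delta_L$ only through $g^{\mu\nu}\bar\nabla_\mu\bar\nabla_\nu$ and through the mean curvature vector $-\nabla\ell$ of the fibres. The coefficients of $\bar\nabla_\mu$ in the frame $(e_A)$ are given by the Christoffel symbols of $g$ and by $\frac12q^{-1}\partial_\mu q$, where $q=q^\delta(u)$, so they are smooth at $\delta=0$. Consequently $L_1$ contains no derivatives along $M$, and $L_2-g^{\mu\nu}\partial_\mu\partial_\nu$ contains at most one.

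\begin{lma}\label{solv}
The following holds.
\begin{enumerate}
\item $\N_\delta(\bar U_\delta)-\delta^2\partial_t\bar U_\delta=\delta^2S_\delta$, where $S_\delta$ is smooth at $\delta=0$ and $\Pi S_0=0$.
\item The bilinear operator $Q=\frac12D^2\N_0(\bar U_0)$ satisfies $\Pi Q(k,k)=0$ for all $k\in\K$.
\end{enumerate}
\end{lma}
\begin{proof}
1. Since $V(\bar G,\bar G)=0$ we have $S_\delta=-I_\delta^*(\partial_t\bar G+2\Ric(\bar G))$. The function $\tr_q\partial_\mu q=2\partial_\mu\ell$ is constant along $F$. In normal coordinates for $g$ the Ricci tensor of $\bar G=g+q$ is therefore given by
\begin{align*}
\Ric(\partial_\mu,\partial_\nu)&=\Ric^g_{\mu\nu}-\nabla_\mu\nabla_\nu\ell-\tfrac14\tr(q^{-1}\partial_\mu q\,q^{-1}\partial_\nu q),\\
\Ric(\partial_\mu,\cdot)|_{TF}&=\tfrac12\dv_q\partial_\mu q,\\
\Ric|_{TF}&=\Ric^q-\tfrac12\Big(\Delta_gq+\partial_{\nabla\ell}q-\sum_\mu\partial_\mu q\,q^{-1}\partial_\mu q\Big).
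\end{align*}
The tensor $I_\delta^*q$ is smooth at $\delta=0$, with value $q_0=\gamma+\sum_ie^{2\lambda_i}d\zeta_i^2$. So only $\Ric^q$ and $\dv_q\partial_\mu q$ could be singular. As $\gamma$ is Ricci-flat and the $\Omega_i$ are harmonic, the Kaluza--Klein formulas \cite[Chapter 9]{besse} give
\[
I_\delta^*\Ric^q=\sum_i\Big(-\tfrac12e^{2\lambda_i}\Omega_i\circ\Omega_i+\tfrac14e^{4\lambda_i}|\Omega_i|^2(d\zeta_i+\delta a_i)^2\Big).
\]
Further, $\delta I_\delta^*\dv_q\partial_\mu q$ is smooth in $\delta$, and at $\delta=0$ it equals $\dv_\gamma\partial_\mu\gamma=0$. Hence $S_\delta$ is smooth at $\delta=0$.

We now test $S_0$ against $\K$. By \eqref{hodge},
\begin{equation}\label{isom}
\kappa(w,w')=\frac14\int\langle dq_0(w),dq_0(w')\rangle\,d\sigma\qquad\text{for }w,w'\in T_u\M .
\end{equation}
Thus the $\sigma$-mean of the $TM\times TM$ block of $S_0$ vanishes by the first equation in \eqref{red}. The mean of the $TM\times\R^r$ block vanishes because the divergence of a symmetric tensor on $F$ is $L^2$-orthogonal to the Killing fields $e_i$. On $TX\oplus\R^r$ the even part of $-S_0$ is
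\[
\partial_tq_0-\partial_{\nabla\ell}q_0-\Big(\Delta_gq_0-\sum_\mu\partial_\mu q_0\,q_0^{-1}\partial_\mu q_0\Big)+\sum_i\Big(\tfrac12e^{4\lambda_i}|\Omega_i|^2d\zeta_i^2-e^{2\lambda_i}\Omega_i\circ\Omega_i\Big).
\]
This tensor is diagonal on $\R^r$ and $J$-invariant on $TX$. By Proposition \ref{known} it remains to test it against $dq_0(w)$ for $w\in T_u\M$. The first bracket is the tension field of $x\mapsto q_0$ for the metric $\frac14\int\tr(q_0^{-1}\cdot q_0^{-1}\cdot)\,d\sigma$ on the space of metrics. By \eqref{isom}, $\M$ is isometrically immersed in this space, so the tangential part of the bracket is $dq_0(\tau(u))$. Together with \eqref{dE} we get
\[
-\frac14\int\langle S_0,dq_0(w)\rangle\,d\sigma=\kappa\big(\partial_tu-du(\nabla\ell)-\tau(u)+\grad E(u),w\big)=0 .
\]

2. By Proposition \ref{known} there is a curve $U(\eps)$ of Ricci-flat product metrics on $X\times\mathcal H_x$ with $U(0)=\bar U_0$ and $U'(0)=k$. Then $\N_0(U(\eps))=\mathcal L_{V(\eps)}U(\eps)$ with $V(0)=0$ and $V'(0)=(\dv k-\frac12d\tr k)^\sharp=0$. Differentiating twice gives
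\[
LU''(0)+2Q(k,k)=\mathcal L_{V''(0)}\bar U_0 .
\]
The elements of $\K$ are divergence-free, so $\Pi$ annihilates the right-hand side.
\end{proof}

\subsection{Approximate solutions}
\begin{Prop}\label{formal}
There are smooth tensors $h_2,h_3,\dots$ on $M\times X\times[0,T]$, independent of $\delta$, such that for every $K\geq2$ the tensor $U^K=\bar U_\delta+\sum_{j=2}^K\delta^jh_j$ satisfies
\[
\N_\delta(U^K)-\delta^2\partial_tU^K=O(\delta^{K+1})
\]
in every $C^l(M\times X\times[0,T])$.
\end{Prop}
\begin{proof}
Put $h_0=h_1=0$ and insert the formal series into \eqref{resc}. The coefficients of $\delta^0$ and $\delta^1$ vanish by Lemma \ref{solv}. For $j\geq2$ the equation of order $j$ is
\begin{equation}\label{order}
Lh_j+L_1h_{j-1}+(L_2-\partial_t)h_{j-2}+\sum_{a+b=j}Q(h_a,h_b)+R_j=0,
\end{equation}
where $R_j$ depends only on $h_2,\dots,h_{j-3}$, and $R_2=S_0$. We choose $h_j$ of parity $(-1)^j$. By \eqref{parity} the equation of order $j$ then has the same parity.

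Let $j\geq2$ be even. Suppose that $h_2,\dots,h_{j-1}$ are such that the equations of order less than $j$ hold, as well as the $\Pi$-projection of the equation of order $j$, which does not involve $h_j$. For $j=2$ this is Lemma \ref{solv}. Then \eqref{order} has an even solution $h_j^0$, and $h_j=h_j^0+k$ is a solution for every section $k$ of $\K$. The operator $L$ is invertible on odd tensors. Hence the equation of order $j+1$ has a unique odd solution, which has the form $h_{j+1}=h_{j+1}^0-L^{-1}L_1k$ with $h_{j+1}^0$ independent of $k$. The projection of the equation of order $j+2$ becomes
\[
\Pi\partial_tk=\Pi(L_2-L_1L^{-1}L_1)k+2\Pi Q(h_2,k)+\text{terms independent of }k.
\]
For $j=2$ one has to read $h_2^0$ in place of $h_2$; the term $\Pi Q(k,k)$ which appears in this case vanishes by Lemma \ref{solv}. The operators $L_1$, $L^{-1}$, $Q$ and $\Pi$ do not differentiate along $M$. In a local frame of the finite-rank bundle $\K$ this is therefore a linear system on $M\times[0,T]$ with principal part $\partial_t-g^{\mu\nu}\partial_\mu\partial_\nu$. We solve it with $k=0$ at $t=0$. This establishes the hypothesis for $j+2$.
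\end{proof}

\subsection{Existence of collapsing Ricci flows}
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm with respect to $\bar G_t$ and its normalized volume. On invariant tensors these are integrals against $m_t\otimes\sigma$, where $m_t$ is proportional to $e^\ell\vol_{g_t}$. The curvature of $\bar G$ is of order $\delta^{-2}$, but the following bound is uniform.

\begin{Prop}\label{linear}
For small $\delta$ and all invariant $h$ we have $(\bar\Delta_Lh,h)\leq C\|h\|^2$.
\end{Prop}
\begin{proof}
Integrate by parts and discard the derivatives in the directions of $M$. This gives $\delta^2(\bar\Delta_Lh,h)\leq\int_Mb_\delta(h)\,dm_t$, where
\[
b_\delta(h)=\int_X\Big(-\big|\delta\bar\nabla h|_{TF}\big|^2+\delta^2\langle\overline{\Rm}*h,h\rangle\Big)d\sigma .
\]
For fixed $(x,t)$ this is a bounded quadratic form on $H^1(X)$ which is smooth in $\delta$, and $b_0(h)=\int\langle Lh,h\rangle d\sigma$. As in \eqref{parity} we have $b_{-\delta}(\iota^*h)=b_\delta(h)$. So the term of first order in $\delta$ pairs the odd part of $h$ with its even part.

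Put $h^\perp=h-\Pi h$. The odd part of $h$ is that of $h^\perp$, and $b_0(h)\leq-c_1\|h^\perp\|_{H^1}^2$ with $c_1>0$ independent of $(x,t)$. Hence
\[
b_\delta(h)\leq-c_1\|h^\perp\|_{H^1}^2+C\delta\|h^\perp\|_{H^1}\|h\|_{H^1}+C\delta^2\|h\|_{H^1}^2 .
\]
Since $\|h\|_{H^1}\leq\|h^\perp\|_{H^1}+C\|h\|_{L^2}$, Young's inequality yields $b_\delta(h)\leq C\delta^2\|h\|_{L^2(X)}^2$ for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{collapse}]
Let $C^l_\delta$ denote the $C^l$-norm on $M\times X$ in the coordinates $(x/\delta,y)$. In these coordinates and the time $t/\delta^2$, equation \eqref{resc} is a quasilinear parabolic system whose structure is uniform in $\delta$ for $U$ close to $\bar U_\delta$.

Fix a large $K$, to be specified below. Let $U$ solve \eqref{resc} with $U(0)=U^K(0)$, and put $h=U-U^K$. Consider an interval $[0,t_*]\subset[0,T]$ on which $U$ exists and $\|h\|_{C^3_\delta}\leq\delta^2$. The initial datum is bounded in every $C^l_\delta$. By the Schauder estimates the same holds for $U$, and hence for $h$, on $[0,t_*]$.

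The segment from $U^K$ to $U$ stays within $C\delta^2$ of $\bar U_\delta$ in $C^3_\delta$. Therefore
\[
\partial_th=\bar\Delta_Lh+\mathcal Bh+O(\delta^{K-1}),
\]
where $\mathcal B$ is a linear operator of second order in $\partial_a$ and $\delta\partial_\mu$ whose coefficients are bounded in $C^1_\delta$. Integrating by parts and using $\delta^2|\overline{\Rm}|\leq C$ we find
\[
(\mathcal Bh,h)\leq C\|\delta\bar\nabla h\|^2+C\|h\|^2\leq-C\delta^2(\bar\Delta_Lh,h)+C'\|h\|^2 .
\]
Moreover $|\partial_t\bar G|_{\bar G}\leq C$. If $C\delta^2<1$, Proposition \ref{linear} now gives
\[
\frac{d}{dt}\|h\|^2\leq C\|h\|^2+C\delta^{2K-2},\qquad\text{and so}\qquad\|h\|\leq C\delta^{K-1}.
\]
Let $n=\dim M$. On unit balls in the coordinates $(x/\delta,y)$ the $L^2$-norm of $h$ is then at most $C\delta^{K-1-n/2}$. Interpolating with the $C^4_\delta$-bound we get
\[
\|h\|_{C^3_\delta}\leq C\delta^{\vartheta(K-1-n/2)},
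\]
where $\vartheta>0$ depends only on $\dim(M\times X)$. Choose $K$ such that the exponent is at least $3$. For small $\delta$ the assumed bound improves to $\delta^2/2$. By continuity $U$ exists on $[0,T]$ and $\|U-\bar U_\delta\|_{C^3_\delta}\leq C\delta^2$. This proves \eqref{close}.

Let $\Psi_t$ be the flow of $-V$ with $\Psi_0=\mathrm{id}$. Then $\Psi_t^*G_t$ is a Ricci flow. By \eqref{close} we have $|V|_{\bar G}\leq C\delta$, so $\Psi_t$ moves points by at most $C\delta$. For $\bar G_t$ the map $\pi$ is a Riemannian submersion with fibres of diameter $O(\delta)$, and it pushes the normalized volume forward to $m_t$. Together with \eqref{close} this gives \textbf{C1} and \textbf{C2}.

For \textbf{C3} we may assume that $\varphi$ is smooth, since heat flows are contractions in the supremum norm. Put $\varphi_t=P_{t,s}\varphi$. The function $\varphi_t\circ\pi$ solves the heat equation of $\bar G$. Its Hessian is bounded uniformly in $\delta$, because the fibres have bounded second fundamental form. Under $\Psi_t$ the heat operator of $\Psi_t^*G_t$ corresponds to $\partial_t-G^{AB}\bar\nabla_A\bar\nabla_B$. By \eqref{close}, the function $\varphi_t\circ\pi\circ\Psi_t$ thus solves the heat equation of $\Psi_t^*G_t$ up to an error $O(\delta^2)$. It differs from $\varphi_t\circ\pi$ by $O(\delta)$, and the maximum principle gives \textbf{C3}.
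\end{proof}

\section{Gradient flows with prescribed energy profile}\label{secprofile}
We now show that the energy of a cell can drop abruptly at a prescribed time.

\begin{Prop}\label{step}
For all $B>0$ and $t_0\in\R$ the function $\exp(-e^{2B(t-t_0)})$ is a limit in $C^\infty([0,T])$ of positive multiples of energy profiles.
\end{Prop}
\begin{proof}
\emph{The cell.} Let $p\geq1$. Let $Y'$ be the blow-up of $\mathbb P^{2p+1}$ along a linear subspace $\mathbb P^p$, with exceptional divisor $D$. Let $Y$ be the blow-up of $Y'\times\mathbb P^1$ along $D\times\{0\}$. This is a smooth toric variety, see \cite{fulton} for the facts used here. Writing $y=x_1+\dots+x_{p+1}$, its moment polytopes are
\[
\Big\{(x,z)\in\R^{2p+1}\times\R:\ x_i\geq0,\ \sum_ix_i\leq a,\ y\geq b,\ 0\leq z\leq A,\ y+z\geq\beta\Big\}.
\]
The numbers $(a,b,\beta,A)$ are integral linear coordinates on $H^2(Y,\R)$, and the class is ample if
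\[
0<b<\beta<a,\qquad\beta-b<A .
\]
The anticanonical class is $(2p+2,p,p+1,2)$, so $Y$ is Fano. Put $\rho_a(y)=y^p(a-y)^p$. Slicing by $y$ we see that the volume of the polytope is a constant multiple of $Av_0-v_1$, where
\[
v_0(a,b)=\int_b^a\rho_a(y)\,dy,\qquad v_1(a,b,\beta)=\int_b^\beta(\beta-y)\rho_a(y)\,dy .
\]

The bundle $-2K_Y$ is very ample. Let $X\to Y$ be the double cover branched along a smooth divisor in $|-2K_Y|$. Then $K_X$ is trivial and $H^1(X,\mathcal O)=H^1(Y,\mathcal O)\oplus H^1(Y,K_Y)=0$. So $X$ is a Calabi--Yau manifold. We identify $H^2(Y,\R)$ with the subspace of $H^{1,1}(X,\R)$ fixed by the covering involution. Ample classes on $Y$ are K\"ahler on $X$, and on them
\[
\Phi=\text{const}-\log(Av_0-v_1).
\]
We take for $c$ the coordinate vector $\partial_\beta$. The involution preserves $\kappa$ and $E$. Hence the gradient flow preserves its fixed set, and is given there by \eqref{ode} for the restriction of $\Phi$.

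\emph{The limit $A\to\infty$.} Write $A=\alpha/\eps$ and $w=(a,b,\alpha)$. Up to an additive constant,
\[
\Phi=\Phi_0(w)+\eps\Lambda(\eps,w,\beta),\qquad\Phi_0=-\log\alpha-\log v_0,
\]
where $\Lambda$ is smooth at $\eps=0$ and $\Lambda(0,\cdot)=v_1/(\alpha v_0)$. The Hessian $\Phi_0''$ is positive definite, since $v_0$ is a multiple of the volume function on the K\"ahler cone of $Y'$. With subscripts denoting derivatives, \eqref{ode} is equivalent to
\begin{align*}
(\Phi_0''+\eps\Lambda_{ww})w'+\eps\Lambda_{w\beta}\beta'&=-\tfrac\eps2e^{2\lambda}\Lambda_{\beta\beta w},\\
\Lambda_{\beta w}w'+\Lambda_{\beta\beta}\beta'&=-\tfrac12e^{2\lambda}\Lambda_{\beta\beta\beta},\\
\lambda'&=-\tfrac\eps2e^{2\lambda}\Lambda_{\beta\beta}.
\end{align*}
At $\eps=0$ we have $\Lambda_{\beta\beta}=\rho_a(\beta)/(\alpha v_0)>0$. So the system can be solved for $(w',\beta',\lambda')$, and the resulting vector field is smooth at $\eps=0$. The limit system is
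\begin{equation}\label{limitode}
w'=0,\qquad\lambda'=0,\qquad\beta'=-\tfrac12e^{2\lambda}\frac{\rho_a'(\beta)}{\rho_a(\beta)}.
\end{equation}
Furthermore $E/\eps=\frac14e^{2\lambda}\Lambda_{\beta\beta}$. By smooth dependence on $\eps$ we conclude: if $\beta\colon[0,T]\to(b,a)$ solves \eqref{limitode}, then $\rho_a(\beta(t))$ is a $C^\infty$-limit of positive multiples of energy profiles.

\emph{The limit $p\to\infty$.} Choose $w=(2,\frac12,1)$ and $e^{2\lambda}=B/p$, and write $\beta=1+\xi/\sqrt p$. Then
\[
\rho_2(\beta)=\Big(1-\frac{\xi^2}p\Big)^p,\qquad\xi'=\frac{B\xi}{1-\xi^2/p}.
\]
Let $\xi(0)=e^{-Bt_0}$. For large $p$ the solution exists on $[0,T]$ and $\beta\in(1,2)$. As $p\to\infty$ we have $\xi\to e^{B(t-t_0)}$ and $\rho_2(\beta)\to\exp(-e^{2B(t-t_0)})$ in $C^\infty([0,T])$.
\end{proof}

\begin{cor}\label{span}
The following holds in $C^\infty([0,T])$.
\begin{enumerate}
\item Every $\chi\geq0$ is a limit of finite sums $-\sum_is_ie_i'$, with energy profiles $e_i$ and constants $s_i\geq0$.
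\item The linear span of the energy profiles is dense.
\end{enumerate}
\end{cor}
\begin{proof}
For the first assertion we may assume $\chi>0$ and extend it to a nonnegative function in $C_c^\infty(\R)$. The kernels $k_B(t)=-\frac d{dt}\exp(-e^{2Bt})$ are positive and satisfy $k_B(t)=Bk_1(Bt)$ and $\int k_B=1$. Hence $\chi*k_B\to\chi$ smoothly as $B\to\infty$. Approximate the convolution by Riemann sums and apply Proposition \ref{step}.

It follows that the derivatives of the energy profiles span a dense subspace. Letting $t_0\to\infty$ in Proposition \ref{step} we see that the closed span of the profiles contains the constants. This gives the second assertion.
\end{proof}

\section{Approximation of super-Ricci flows by the reduced system}\label{secdense}
\begin{thm}\label{dense}
Let $(M,g,f)$ be a super-Ricci flow, $l\in\mathbb N$ and $\eps>0$. Then there are a configuration, a smooth solution $(\hat g,u)$ of \eqref{red} on $M\times[0,T]$ and a function $c_0(t)$ such that
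\[
\sup_t\Big(\|\hat g_t-g_t\|_{C^l(M)}+\|\ell\circ u_t+f_t-c_0(t)\|_{C^l(M)}\Big)<\eps .
\]
\end{thm}

We may assume that $\Theta>0$. Indeed, for $\eta>0$ put $s(t)=(1-e^{-\eta t})/\eta$. The flow $(e^{\eta t}g_{s(t)},f_{s(t)})$ has the tensor $\Theta_{s(t)}+\frac\eta2e^{\eta t}g_{s(t)}>0$, and it converges smoothly to $(g,f)$ as $\eta\to0$.

We work in a gauge adapted to $(g,f)$. In this section $\nabla$ refers to $g_t$. For a metric $\hat g$ put $\hat V=V(\hat g,g_t)-\nabla f_t$, with $V$ as in \eqref{rdt}, and
\begin{align*}
\D(\hat g)&=-2\Ric(\hat g)+\mathcal L_{\hat V}\hat g,\\
A_{\hat g}\varphi&=\Delta_{\hat g}\varphi+d\varphi(\hat V)=\hat g^{\mu\nu}\nabla_\mu\nabla_\nu\varphi-d\varphi(\nabla f).
\end{align*}
Then $\D(\hat g)-\hat g^{\mu\nu}\nabla_\mu\nabla_\nu\hat g$ is of first order in $\hat g$, and $\partial_tg=\D(g)+2\Theta$. All systems below are quasilinear parabolic with principal part $\partial_t-\hat g^{\mu\nu}\nabla_\mu\nabla_\nu$. We use two standard facts.
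\begin{description}
\item[P1] If such a system has a smooth solution on a compact time interval, then for $C^\infty$-close coefficients and initial data it has a $C^\infty$-close solution on the same interval.
\item[P2] Let $\hat g_t$ be smooth and $t_*\in[0,T]$. The values at time $t_*$ of the smooth solutions of $\partial_t\varphi=A_{\hat g}\varphi$ on $M\times[0,T]$ are dense in $C^\infty(M)$.
\end{description}
To see \textbf{P2} for $t_*>0$, take a distribution which annihilates these values and use it as terminal datum of the adjoint equation. The solution is smooth for $t<t_*$ and vanishes at $t=0$. By backward uniqueness \cite{lm} it vanishes for all $t<t_*$. So the distribution is zero, and the Hahn--Banach theorem applies.

For $\tau>0$ let $t_j=j\tau$, where $j\geq0$ and $t_j<T$. Let $(\chi_j)$ be a smooth partition of unity on $[0,T]$ with $\chi_0$ supported in $[0,2\tau)$ and $\chi_j$ supported in $(t_j,t_j+2\tau)$ for $j\geq1$.

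\subsection{Ricci flow coupled to solutions of the heat equation}
We apply Nash's theorem \cite{nash} to the metric $\Theta_t+dt^2$ on $M\times[0,T]$. This gives a smooth family of maps $\Xi_t\colon M\to\R^d$ with $d\Xi_t\cdot d\Xi_t=\Theta_t$. We first let $\Xi$ evolve by the heat equation and restart it at the times $t_j$.

\begin{lma}\label{restart}
For small $\tau$ the system
\begin{equation}\label{sys1}
\begin{aligned}
\partial_t\hat g&=\D(\hat g)+2\sum_j\chi_j\,d\varphi_j\cdot d\varphi_j,&\hat g_0&=g_0,\\
\partial_t\varphi_j&=A_{\hat g}\varphi_j\quad\text{on }[t_j,T],&\varphi_j(t_j)&=\Xi_{t_j},
\end{aligned}
\end{equation}
has a smooth solution up to time $T$, and $\sup_t\|\hat g_t-g_t\|_{C^l}\to0$ as $\tau\to0$ for every $l$.
\end{lma}
\begin{proof}
Fix an integer $l>\dim M/2+3$. We solve \eqref{sys1} on the successive intervals $[t_j,t_{j+1}]$ as long as $k=\hat g-g$ satisfies $\|k\|_{H^l}\leq\eps_0$. Here $\eps_0$ is so small that $\frac12g\leq\hat g\leq2g$. In this proof constants do not depend on $\tau$.

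The difference $\psi=\varphi_j-\Xi$ vanishes at time $t_j$ and solves
\[
\partial_t\psi=A_{\hat g}\psi+(A_{\hat g}-\partial_t)\Xi .
\]
The coefficients and the source term are bounded in $H^l$. The usual energy estimate gives $\frac d{dt}\|\psi\|_{H^l}^2\leq C\|\psi\|_{H^l}^2+C$. So $\varphi_j$ stays bounded in $H^l$, and $\|\psi\|_{H^l}^2\leq C\tau$ on the support of $\chi_j$. Since $\sum_j\chi_j=1$, the error $R=\sum_j\chi_j\,d\varphi_j\cdot d\varphi_j-\Theta$ satisfies $\|R\|^2_{H^{l-1}}\leq C\tau$.

Now $\partial_tk=\D(g+k)-\D(g)+2R$, and the energy estimate for this equation reads
\[
\frac d{dt}\|k\|_{H^l}^2\leq-c_1\|k\|_{H^{l+1}}^2+C\|k\|_{H^l}^2+C\|R\|_{H^{l-1}}\|k\|_{H^{l+1}}\leq C\|k\|_{H^l}^2+C\tau
\]
with $c_1>0$. Thus $\|k\|_{H^l}^2\leq C\tau$. For small $\tau$ this is less than $\eps_0^2$, so the solution extends smoothly to $[0,T]$. As $l$ is arbitrary, the claim follows from the Sobolev embedding.
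\end{proof}

Next we remove the restarts and replace the $\chi_j$ by derivatives of energy profiles.

\begin{lma}\label{caloric}
For all $l$ and $\eps>0$ there are finitely many energy profiles $e_i$ and a smooth solution on $M\times[0,T]$ of
\begin{equation}\label{sys2}
\partial_t\hat g=\D(\hat g)-2\sum_ie_i'\,d\varphi_i\otimes d\varphi_i,\qquad\partial_t\varphi_i=A_{\hat g}\varphi_i,
\end{equation}
with real-valued $\varphi_i$, such that $\sup_t\|\hat g_t-g_t\|_{C^l}<\eps$.
\end{lma}
\begin{proof}
Fix a solution from Lemma \ref{restart} with $\sup_t\|\hat g_t-g_t\|_{C^l}<\eps$. We modify it for $j=1,2,\dots$ in turn. On $[0,t_j]$ the metric does not depend on $\varphi_j,\varphi_{j+1},\dots$, because the corresponding cut-off functions vanish there. By \textbf{P2} we can solve $\partial_t\varphi_j=A_{\hat g}\varphi_j$ on $[0,t_j]$ in such a way that $\varphi_j(t_j)$ is arbitrarily close to $\Xi_{t_j}$. We continue the system from time $t_j$ with this datum. By \textbf{P1}, applied on the successive intervals, the solution exists up to time $T$ and $\hat g$ changes arbitrarily little. After finitely many steps all $\varphi_j$ are defined on $[0,T]$.

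Keeping the initial data fixed, we now replace each $\chi_j$ by a sum as in Corollary \ref{span}. By \textbf{P1} this again changes $\hat g$ arbitrarily little. Splitting the $\varphi_j$ into components and absorbing the constants $\sqrt{s_i}$ into them gives \eqref{sys2}.
\end{proof}

\subsection{Realization by Calabi--Yau fibres}
In our gauge the reduced system of a configuration is
\begin{equation}\label{red2}
\begin{aligned}
\partial_t\hat g&=\D(\hat g)+2\sum_iu_i^*\kappa_i,\\
\partial_tu_i&=A_{\hat g}u_i+\hat g^{\mu\nu}\Gamma_i(u_i)(\partial_\mu u_i,\partial_\nu u_i)-\grad E_i(u_i).
\end{aligned}
\end{equation}
Here each $\M_i$ is regarded as an open subset of a vector space, and $\Gamma_i$ are the Christoffel symbols of $\kappa_i$. The right-hand side of the second equation equals $\tau(u_i)+du_i(\hat V)-\grad E_i(u_i)$.

Let $\bar u$ be a gradient flow line of a cell, with energy profile $e$. Suppose that the configuration contains $N$ copies of this cell, all with the same map $\bar u(t)+\eta v(x,t)$. For these copies the second equation in \eqref{red2} becomes
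\begin{equation}\label{veq}
\partial_tv=A_{\hat g}v+\eta\,\hat g^{\mu\nu}\Gamma(\bar u+\eta v)(\partial_\mu v,\partial_\nu v)-\frac{\grad E(\bar u+\eta v)-\grad E(\bar u)}\eta .
\end{equation}
They contribute
\begin{equation}\label{contrib}
2N\eta^2\kappa_{\bar u+\eta v}(dv,dv)\quad\text{to }\partial_t\hat g,\qquad N\ell(\bar u+\eta v)\quad\text{to }\ell\circ u .
\end{equation}
Equation \eqref{veq} is smooth at $\eta=0$, and $\bar u'$ solves the linearized gradient flow. Hence, if $\partial_t\varphi=A_{\hat g}\varphi$, then $v=\varphi\bar u'$ solves \eqref{veq} for $\eta=0$. For this $v$, Lemma \ref{profile} gives
\begin{equation}\label{vid}
\kappa_{\bar u}(dv,dv)=-e'\,d\varphi\otimes d\varphi,\qquad d\ell_{\bar u}(v)=2e\varphi .
\end{equation}
We will use $\eta=N^{-1/2}$ to adjust the metric and $\eta=N^{-1}$ to adjust the weight.

\begin{proof}[Proof of Theorem \ref{dense}]
Below, `close' refers to the norm $\sup_t\|\cdot\|_{C^{l+3}(M)}$.

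\emph{The metric.} Take a solution of \eqref{sys2} with $\hat g$ close to $g$. For each $i$ take $N$ copies of a cell with profile $e_i$, and let $\eta=N^{-1/2}$. By \eqref{veq} and \eqref{contrib} with $N\eta^2=1$, the system \eqref{red2} turns into a system for $\hat g$ and the $v_i$ whose size does not depend on $N$ and whose coefficients are smooth at $\eta=0$. By \eqref{vid} it is solved for $\eta=0$ by $\hat g$ and $v_i=\varphi_i\bar u_i'$. By \textbf{P1} it has a nearby solution for large $N$. We fix such an $N$. This gives a smooth solution $(\hat g,u)$ of \eqref{red2} on $M\times[0,T]$ with $\hat g$ as close to $g$ as we wish.

\emph{The weight.} Put $k=-f-\ell\circ u$, a smooth function on $M\times[0,T]$. By \textbf{P2} there are solutions $\psi_j$ of $\partial_t\psi_j=A_{\hat g}\psi_j$ on $M\times[0,T]$ with $\psi_j(t_j)$ arbitrarily close to $k(t_j)$ in $C^\infty(M)$. In each Sobolev norm, $\psi_j-k$ is then $O(\sqrt\tau)$ on the support of $\chi_j$, by the energy estimate used in Lemma \ref{restart}. So $\sum_j\chi_j\psi_j$ is close to $k$ for small $\tau$. By Corollary \ref{span} we may replace each $\chi_j$ by a linear combination of energy profiles. Thus there are finitely many energy profiles $\tilde e_i$ and solutions $\tilde\varphi_i$ of $\partial_t\tilde\varphi_i=A_{\hat g}\tilde\varphi_i$ such that $\sum_i2\tilde e_i\tilde\varphi_i$ is close to $k$.

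For each $i$ we add to the configuration $N'$ copies of a cell with a gradient flow line $\tilde u_i$ of profile $\tilde e_i$, now with $\eta=1/N'$. By \eqref{contrib} their contribution to $\partial_t\hat g$ carries the factor $\eta$. So for $\eta=0$ the enlarged system is solved by the previous $(\hat g,u)$ and $\tilde v_i=\tilde\varphi_i\tilde u_i'$. By \textbf{P1}, for large $N'$ there are solutions which converge smoothly to this one. By \eqref{contrib} and \eqref{vid} the new cells add
\[
N'\sum_i\ell_i(\tilde u_i(t))+\sum_i2\tilde e_i\tilde\varphi_i+o(1)
\]
to $\ell\circ u$. The first term depends only on time, and we call it $c_0(t)$. For large $N'$ we thus have a solution of \eqref{red2}, again denoted by $(\hat g,u)$, with $\hat g$ close to $g$ and $\ell\circ u-c_0$ close to $-f$.

\emph{The gauge.} The vector field
\[
\nabla^{\hat g}(\ell\circ u)-\hat V=\nabla^{\hat g}(\ell\circ u)+\nabla f-V(\hat g,g)
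\]
is now as small as we wish in $C^{l+2}(M)$, uniformly in $t$. Its flow is therefore close to the identity in $C^{l+1}$. Pulling $(\hat g,u)$ back by this flow replaces $\hat V$ by $\nabla^{\hat g}(\ell\circ u)$, that is, it turns \eqref{red2} into \eqref{red}. The resulting solution satisfies the asserted estimate.
\end{proof}

\section{Identification of the limits of Ricci flows}\label{secmain}
\begin{proof}[Proof of Theorem A]
Let $(M,g,f)$ be a super-Ricci flow. Theorem \ref{dense} with $l=2$ and $\eps=1/j$ provides solutions $(\hat g^j,u^j)$ of \eqref{red} for configurations with fibres $F^j$. The weighted flows $(M,\hat g^j,-\ell\circ u^j)$ converge to $(M,g,f)$ with respect to the identity map. Indeed, adding a function of time to the weight changes neither the normalized measure nor the heat flow, so \textbf{C1} and \textbf{C2} are clear. Condition \textbf{C3} follows from the maximum principle, since the coefficients of the heat operators converge uniformly.

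Fix a dense sequence in $C(M)$. By Theorem \ref{collapse} there is a Ricci flow on $M\times F^j$ whose errors in \textbf{C1}, \textbf{C2} and \textbf{C3} relative to $(M,\hat g^j,-\ell\circ u^j)$ are at most $1/j$, where \textbf{C3} is tested on the first $j$ functions of the sequence. By the triangle inequality and the contractivity of the heat flows, these Ricci flows converge to $(M,g,f)$.

For the converse we argue as in \cite{mt}. On any weighted flow, solutions of the heat equation satisfy
\begin{equation}\label{bochner}
(\partial_t-\Delta+\nabla f\cdot\nabla)|\nabla\varphi|^2=-2|\nabla^2\varphi|^2-2\Theta(\nabla\varphi,\nabla\varphi).
\end{equation}
In particular the heat flow of a Ricci flow does not increase Lipschitz constants. Let Ricci flows on $M^j$ converge to $(M,g,f)$, and let $\varphi$ be $1$-Lipschitz for $d_s$. The functions
\[
\varphi^j(z)=\inf_{z'}\big(\varphi(\pi^jz')+d^j_s(z,z')\big)
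\]
are $1$-Lipschitz for $d^j_s$, and $\|\varphi^j-\varphi\circ\pi^j\|_\infty\to0$ by \textbf{C1}. From \textbf{C1} and \textbf{C3} we deduce that $P_{t,s}\varphi$ is $1$-Lipschitz for $d_t$.

Now let $s<T$ and let $v$ be a $g_s$-unit vector at $x\in M$. Choose a $1$-Lipschitz function $\varphi$ which near $x$ is the signed distance from the hypersurface $\exp_x(v^\perp)$. Then $|\nabla\varphi|=1$ near $x$ and $\nabla^2\varphi(x)=0$. Near $x$ the function $P_{t,s}\varphi$ is smooth up to $t=s$, and $|\nabla P_{t,s}\varphi|\leq1$. So \eqref{bochner} at $(x,s)$ gives $\Theta(v,v)\geq0$. By continuity this also holds for $s=T$.
\end{proof}

\begin{remark}
The measures in \textbf{C2} are normalized at each time separately. Conditions which involve the rate of change of the total volume, such as the one studied in \cite{fh}, are not invariant under this normalization, and Theorem A makes no assertion about them.
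\end{remark}

\begin{remark}
The construction gives no bound on the dimension or on the curvature of the approximating flows, and we do not characterize the limits of Ricci flows of bounded dimension. Theorem A extends by a diagonal argument to limits of smooth super-Ricci flows. Whether every non-smooth super-Ricci flow in the sense of \cite{sturm,ks} is such a limit is not decided here.
\end{remark}

\end{document}
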